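\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}

\title[Fourier--Jacobi periods and Fourier coefficients]{Bounds for Fourier--Jacobi periods and Fourier coefficients of Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a Siegel cusp form of degree two and weight $k$. We prove that its Fourier--Jacobi coefficients satisfy $\|\phi_m\|\ll m^{k/2-5/16+\ve}$, and deduce that its Fourier coefficients satisfy $a(T)\ll(\det T)^{k/2-13/32+\ve}$. These bounds improve the savings $2/9$ and $13/36$ obtained by Kohnen in 1993. In degree three we obtain the saving $11/36$.
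\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a Siegel cusp form of weight $k$ for $\Sp_4(\ZZ)$. We may assume that $k\geq 10$, since $F=0$ otherwise. Put $e(x)=e^{2\pi ix}$, and write
$$
F(Z)=\sum_{T}a(T)e(\tr TZ),\qquad
T=\begin{pmatrix}\ell&r/2\\ r/2&n\end{pmatrix},\quad
Z=\begin{pmatrix}\tau'&z\\ z&\tau\end{pmatrix}.
$$
We identify $T=[\ell,r,n]$ with the positive definite integral form $T(x,y)=\ell x^2+rxy+ny^2$. We put $D=4\ell n-r^2=4\det T$, and denote by $\min T$ the least positive value of $T$ on $\ZZ^2$. The coefficient $a(T)$ depends only on the $\SL_2(\ZZ)$-class $[T]$. Reduction theory gives $\min T\leq\sqrt{D/3}$.

The number $a(T)$ is a twisted average of $F$ over a closed orbit of a three-dimensional unipotent group. Averaging over a one-parameter subgroup gives the Fourier--Jacobi coefficient $\phi_m$:
$$
\phi_m(\tau,z)e(m\tau')=\int_0^1F\begin{pmatrix}\tau'+t&z\\ z&\tau\end{pmatrix}e(-mt)\,dt.
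$$
This is a Jacobi cusp form of weight $k$ and index $m$. With $\tau=\tau_1+i\tau_2$ and $z=z_1+iz_2$, the Petersson norm of such a form is given by
$$
\|\phi\|^2=\int_{(\SL_2(\ZZ)\ltimes\ZZ^2)\backslash(\HH\times\CC)}
|\phi(\tau,z)|^2\,\tau_2^{k-3}e^{-4\pi mz_2^2/\tau_2}\,d\tau_1\,d\tau_2\,dz_1\,dz_2 .
$$

Throughout, $\ve>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $F$, $k$ and $\ve$. The divisor function is denoted by $d(\cdot)$.

\subsection{Bounds for Fourier--Jacobi periods}
The trivial bound is $\|\phi_m\|\ll m^{k/2}$. A conjecture going back to Kohnen and Skoruppa \cite{KS} predicts that $\|\phi_m\|\ll m^{(k-1)/2+\ve}$. Kohnen \cite{K1,K2} proved the following two estimates, which are also recalled in \cite[Section 1.1]{A}.

\begin{lemma}[Kohnen]\label{lem:kohnen}
We have $\|\phi_m\|\ll m^{k/2-2/9+\ve}$. Moreover, if $\phi$ is any Jacobi cusp form of weight $k>2$ and index $m$, then its coefficients satisfy
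\begin{equation}\label{eq:kohnen}
c_\phi(n,r)\ll D^{\ve}\Big(1+\frac m{D^{1/2}}\Big)^{1/2}\Big(\frac Dm\Big)^{(k-1)/2}\|\phi\|,
\qquad D=4mn-r^2.
\end{equation}
\end{lemma}

The exponent $2/9$ comes from the functional equation of the Dirichlet series $\sum\|\phi_m\|^2m^{-s}$. It has remained the best unconditional one; see \cite{A}. Our main result improves it.

\begin{theorem}\label{thm:main}
For every $m\geq1$,
$$
\|\phi_m\|\ll_{F,\ve} m^{k/2-5/16+\ve}.
$$
\end{theorem}

\subsection{Bounds for Fourier coefficients}
Hecke's argument gives $a(T)\ll(\det T)^{k/2}$. The conjecture of Resnikoff and Salda\~na \cite{RS} predicts a saving of $3/4$ in the exponent, at least for fundamental discriminants. For general $F$ and $T$ the saving cannot exceed $1/2$, because of the Saito--Kurokawa lifts \cite{BR}. The saving $1/2$ is known under the generalized Riemann hypothesis; see \cite{CMS}.

Unconditionally, Kitaoka \cite{Ki} obtained the saving $1/4$, and Kohnen deduced from Lemma \ref{lem:kohnen} the saving $13/36$. Assing \cite{A} improved \eqref{eq:kohnen} for fundamental $T$ with small minimum. An improvement valid for all $T$ has remained an open problem; see the introductions of \cite{A} and \cite{PPSS}. Theorem \ref{thm:main} provides one.

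\begin{theorem}\label{thm:two}
For every positive definite $T$,
$$
a(T)\ll_{F,\ve}(\min T)^{3/16}(\det T)^{(k-1)/2+\ve}.
$$
In particular, $a(T)\ll_{F,\ve}(\det T)^{k/2-13/32+\ve}$.
\end{theorem}

\subsection{Fourier coefficients in degree three}
Higher degrees were studied by B\"ocherer and Kohnen \cite{BK}. In degree three the best saving known to us is $1/4$, due to Breulmann; see the discussion in \cite{Br}. The first step of our argument already improves it.

\begin{theorem}\label{thm:three}
The Fourier coefficients of a Siegel cusp form $F$ of weight $k$ for $\Sp_6(\ZZ)$ satisfy
$$
a(T)\ll_{F,\ve}(\det T)^{k/2-11/36+\ve}.
$$
\end{theorem}

\subsection{Remarks}
The plan of the proof has a parallel in the work of Tanis and Vishe \cite{TV} on twisted horocycle averages, which refines a method of Venkatesh \cite{V}. There a twisted unipotent period is bounded by the mean square of a partial twisted average. In \cite{V} this mean square is controlled by mixing and equidistribution, and the exponent depends on spectral information. In \cite{TV} the troublesome terms are instead written in the Kirillov model, where a twisted average is a multiplier concentrated on few frequencies. The resulting bounds are then fed back into the argument.

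In our setting the partial average is $\phi_m$, and \eqref{eq:kohnen} is the passage to its mean square. Kohnen estimates this mean square through Eisenstein series. We write it in terms of frequencies. The multiplier is then supported on the classes $[T]$ of discriminant about $m$ which represent $m$. These are about $m$ classes out of $m^{3/2}$, and we must show that the coefficients of $F$ do not concentrate on them. To do so we sort the classes by their minimum $\ell$ and return to the Fourier--Jacobi coefficients $\phi_\ell$, now with $\ell$ at most about $m^{1/2}$. No estimate from \cite{TV} is used.

The main new tool is Proposition \ref{prop:sieve}, a large sieve inequality for sparse sets of coefficients of a Jacobi form. Its proof bounds a bilinear form in Sali\'e sums by an additive energy. This way of treating modular square roots appears in the work of Dunn, Kerr, Shparlinski and Zaharescu \cite{DKSZ}. Such energies are averaged over the modulus in \cite{KSSZ}. Here the square roots alone fill up the residues and give no saving. The saving comes from pairing them with the index of the theta component.

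Theorem \ref{thm:main} can also be inserted in \cite{A}, where it replaces $(\min T)^{5/18}$ by $(\min T)^{3/16}$ in Theorem 1.1. The conjectures of Kohnen--Skoruppa and Resnikoff--Salda\~na remain open.

\section{Fourier models and Poincar\'e series}

\subsection{The theta decomposition}
For $\ell\geq1$, let
$$
\Xi_\ell=\{\xi=(D,r):\ D\geq1,\ r\in\ZZ/2\ell\ZZ,\ D\equiv-r^2 \bmod 4\ell\}.
$$
We put $-\xi=(D,-r)$. When an integer is needed, we take $-\ell<r\leq\ell$ and $n=(D+r^2)/4\ell$. Thus $\xi$ corresponds to the form $[\ell,r,n]$.

Let $\phi$ be a Jacobi cusp form of weight $k$ and index $\ell$. Its coefficient $c_\phi(n,r)=c_\phi(\xi)$ depends only on $\xi$, and $c_\phi(-\xi)=(-1)^kc_\phi(\xi)$. We normalize by setting
$$
A_\phi(\xi)=c_\phi(\xi)D^{3/4-k/2},\qquad \lambda(\phi)=\ell^{1-k}\|\phi\|^2 .
$$
Let $h_r(\tau)=\sum_Dc_\phi(D,r)e(D\tau/4\ell)$. By \cite[Section 5]{EZ}, the function $\tau_2^{k-1/2}\sum_r|h_r(\tau)|^2$ is invariant under $\SL_2(\ZZ)$, and
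\begin{equation}\label{eq:theta}
\|\phi\|^2\asymp\ell^{-1/2}\int_{\SL_2(\ZZ)\backslash\HH}\ \sum_{r\bmod 2\ell}|h_r(\tau)|^2\,\tau_2^{k-5/2}\,d\tau_1\,d\tau_2 .
\end{equation}

\begin{lemma}\label{lem:parseval}
We have
\begin{equation}\label{eq:upper}
\lambda(\phi)\ll\frac1\ell\sum_{\xi\in\Xi_\ell}|A_\phi(\xi)|^2e^{-D/\ell}.
\end{equation}
For $X\geq\ell$ we also have
\begin{equation}\label{eq:lower}
\sum_{\xi\in\Xi_\ell,\ D\leq X}|A_\phi(\xi)|^2\ll X\lambda(\phi).
\end{equation}
\end{lemma}

\begin{proof}
By Parseval's identity, the integrand of \eqref{eq:theta} has integral
$$
\sum_{\xi}|c_\phi(\xi)|^2\int_Y^\infty e^{-\pi D\tau_2/\ell}\,\tau_2^{k-5/2}\,d\tau_2
$$
over the strip $|\tau_1|\leq1/2$, $\tau_2\geq Y$. For $Y=\sqrt3/2$ the strip contains a fundamental domain, and the last integral is $\ll(\ell/D)^{k-3/2}e^{-D/\ell}$. This gives \eqref{eq:upper}.

For $Y=\ell/X$ the strip covers each point of $\SL_2(\ZZ)\backslash\HH$ at most $O(X/\ell)$ times, by \cite[Lemma 2.10]{I}. The last integral is then $\gg(\ell/D)^{k-3/2}$ whenever $D\leq X$. This gives \eqref{eq:lower}.
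\end{proof}

\subsection{Mean values}
Put $A(T)=a(T)D^{3/4-k/2}$ and $\lambda(m)=\lambda(\phi_m)$. Theorem \ref{thm:main} is the assertion that $\lambda(m)\ll m^{3/8+\ve}$.

Let $R(T,m)$ be the number of primitive vectors $(x,y)\in\ZZ^2$ with $T(x,y)=m$. If $[m,r,n]={}^tUTU$ with $U\in\SL_2(\ZZ)$, then the first column of $U$ is such a vector, and it determines $r$ modulo $2m$. Hence \eqref{eq:upper} gives
\begin{equation}\label{eq:model}
\lambda(m)\ll\frac1m\sum_{[T]}R(T,m)\,|A(T)|^2e^{-D/m}.
\end{equation}
We shall use the classical fact that a positive definite integral binary form represents a positive integer $N$ in $O(d(N))$ ways, with an absolute implied constant.

For $L\geq1$ and an integer $g\geq1$, let
$$
\Lambda(L,g)=\sum_{\ell\leq L,\ g\mid\ell}\lambda(\ell).
$$
Each class $[T]$ contains a form $[\ell,r,n]$ with $\ell=\min T$. If an integer $f\geq1$ divides all coefficients of $T$, written $f\mid T$, then $f\mid\ell$. So \eqref{eq:lower} yields
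\begin{equation}\label{eq:classes}
\sum_{[T]:\ D\leq X,\ f\mid T}|A(T)|^2\ll X\Lambda(X^{1/2},f).
\end{equation}

The function $(\det\operatorname{Im}Z)^k|F(Z)|^2$ is bounded. Take $\operatorname{Im}\tau'=z_2^2/\tau_2+1/L$, apply Parseval's identity in $\operatorname{Re}\tau'$, and integrate over $(\tau,z)$. This gives $\sum_{\ell\leq L}\|\phi_\ell\|^2\ll L^k$. Summing over dyadic ranges and using \eqref{eq:classes}, we obtain
\begin{equation}\label{eq:mean}
\Lambda(L,1)\ll L,\qquad \sum_{[T]:\ D\leq X}|A(T)|^2\ll X^{3/2}.
\end{equation}

The next lemma will absorb the losses caused by common factors of $\ell$ and $m$. It is proved by iterating \eqref{eq:model} and \eqref{eq:classes}.

\begin{lemma}\label{lem:multiples}
Uniformly in $L$ and $g$, we have $\Lambda(L,g)\ll L^{1+\ve}g^{-1/2}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:count}
\sum_{\ell\leq L,\ g\mid\ell}R(T,\ell)\ll d(g)\Big(1+\frac{L f^{1/2}}{(gD)^{1/2}}\Big),
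\end{equation}
where $f$ is the greatest common divisor of $g$ and the coefficients of $T$.

Let $T_0$ be the primitive form proportional to $T$. The condition $g\mid T(x,y)$ is equivalent to $(g/f)\mid T_0(x,y)$. Let $p^j\,\|\,(g/f)$ with $j\geq1$. After a change of basis we have $T_0=[\alpha,\beta,\gamma]$ with $p\nmid\alpha$. If $(x,y)$ is primitive and $p^j\mid T_0(x,y)$, then $p\nmid y$, and $t=x/y$ is a root of $\alpha t^2+\beta t+\gamma$ modulo $p^j$. Two roots $t,t_0$ satisfy
$$
(t-t_0)\big(\alpha(t+t_0)+\beta\big)\equiv0\bmod p^j .
$$
Hence the roots lie in at most two classes modulo $p^{\lceil j/2\rceil}$.

It follows that the vectors counted in \eqref{eq:count} lie in at most $d(g)$ sublattices, each of index at least $(g/f)^{1/2}$. They also lie in a centred ellipse of area $2\pi L/\sqrt D$. A centred ellipse of area $V$ contains $O(1+V/I)$ primitive vectors of $\ZZ^2$ from a sublattice of index $I$. This proves \eqref{eq:count}.

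Now suppose that $\Lambda(L,g)\ll L^{1+\theta}g^{-1/2}$ for all $L$ and $g$. This holds with $\theta=1/2$ by \eqref{eq:mean}, since the sum is empty when $g>L$. By \eqref{eq:classes} and a dyadic decomposition,
$$
\sum_{[T]:\ f\mid T}|A(T)|^2D^{-1/2}e^{-D/L}\ll L^{1+\theta/2}f^{-1/2}.
$$
For $g\leq L$, the estimates \eqref{eq:model}, \eqref{eq:mean} and \eqref{eq:count} therefore give
$$
\sum_{L/2<\ell\leq L,\ g\mid\ell}\lambda(\ell)
\ll\frac{d(g)}{L}\Big(L^{3/2}+\frac{L}{g^{1/2}}\sum_{f\mid g}L^{1+\theta/2}\Big)
\ll L^{1+\theta/2+\ve}g^{-1/2}.
$$
Thus $\theta$ may be replaced by $\theta/2+\ve$. Finitely many repetitions prove the lemma.
\end{proof}

\subsection{Poincar\'e series}
We recall the formulas of Gross, Kohnen and Zagier \cite[Section II.2]{GKZ}, valid for $k>2$. For each $\xi\in\Xi_\ell$ there is a Jacobi cusp form $P_\xi$ of weight $k$ and index $\ell$ such that
\begin{equation}\label{eq:pairing}
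\langle\phi,P_\xi\rangle=\gamma_k\,\ell^{k-2}D^{3/2-k}c_\phi(\xi)
\end{equation}
for all $\phi$. Its coefficient at $\xi'=(D',r')$ is given by
\begin{multline}\label{eq:petersson}
\Big(\frac D{D'}\Big)^{k/2-3/4}c_{P_\xi}(\xi')\\
=\sum_\pm(\pm1)^k\bigg(\delta_{\xi,\pm\xi'}
+\frac{\gamma_k'}{\ell^{1/2}}\sum_{c\geq1}\frac{H_c(\xi,\pm\xi')}{c^{3/2}}
J_{k-3/2}\Big(\frac{\pi\sqrt{DD'}}{\ell c}\Big)\bigg).
\end{multline}
Here $\gamma_k>0$ and $\gamma_k'$ depend only on $k$, and
$$
H_c(\xi,\xi')=e\Big(\frac{rr'}{2\ell c}\Big)\sum_{a\in(\ZZ/c\ZZ)^\times}\ \sum_{t\bmod c}
e\Big(\frac{a(\ell t^2+rt+n)+\bar an'+r't}{c}\Big).
$$
This sum does not depend on the integers chosen to represent $r$ and $r'$.

Write $c=uq$, where $q$ is the product of the primes $p$ with $p\,\|\,c$ and $p\nmid2\ell$. Let $\bar q$ be an inverse of $q$ modulo $2\ell u$, and let $w$ be an inverse of $2\ell u$ modulo $q$. For $a\in(\ZZ/u\ZZ)^\times$ and $r,r'\in\ZZ$, put
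$$
G_a(r,r')=e\Big(\frac{\bar qrr'}{2\ell u}\Big)\sum_{t\bmod u}
e\Big(\frac{\bar q\,(a\ell t^2+(ar+r')t)}{u}\Big).
$$

\begin{lemma}\label{lem:factor}
Let $\eta$ run over representatives of the $d(q)$ square classes in $(\ZZ/q\ZZ)^\times$. There is a number $\vartheta$ of modulus one, independent of $\xi$ and $\xi'$, such that
\begin{multline*}
H_c(\xi,\xi')=\frac{\vartheta q}{d(q)}\sum_{a\in(\ZZ/u\ZZ)^\times}
e\Big(\frac{\bar q(an+\bar an')}u\Big)G_a(r,r')\\
\times\sum_\eta\Big(\frac\eta q\Big)
\sum_{\substack{x,x'\bmod q\\ \eta x^2\equiv D,\ \eta x'^2\equiv D'}}e\Big(\frac{w\eta xx'}q\Big).
\end{multline*}
Moreover, $|G_a(r,r')|^2\leq u\,(2\ell,u)$, and
\begin{equation}\label{eq:orth}
\sum_{-\ell<r\leq\ell}G_a(r,r_1)G_a(r,r_2)\overline{G_a(r,r_3)G_a(r,r_4)}=0
\end{equation}
unless $r_1+r_2\equiv r_3+r_4\bmod2\ell$.
\end{lemma}

\begin{proof}
Split the sums over $a$ and $t$ by the Chinese remainder theorem, and use
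$$
\frac1{2\ell uq}\equiv\frac{\bar q}{2\ell u}+\frac wq\bmod1 .
$$
Modulo $q$, the sum over $t$ is a quadratic Gauss sum. Completing the square produces the factor $e(-wrr'/q)$, which cancels $e(wrr'/q)$. Up to a constant of modulus one, what remains of the part modulo $q$ is
$$
q^{1/2}\sum_{a\in(\ZZ/q\ZZ)^\times}\Big(\frac aq\Big)e\Big(\frac{b(aD+\bar aD')}q\Big),
\qquad 2b\equiv w\bmod q.
$$
For an odd prime $p\nmid b$, let $g_p=\sum_{x\bmod p}e(x^2/p)$. Then
$$
\sum_{a\bmod p}\Big(\frac ap\Big)e\Big(\frac{b(aD+\bar aD')}p\Big)
=\frac{g_p}2\sum_\eta\Big(\frac{b\eta}p\Big)
\sum_{\substack{x,x'\bmod p\\ \eta x^2\equiv D,\ \eta x'^2\equiv D'}}e\Big(\frac{2b\eta xx'}p\Big).
$$
If $p\nmid(D,D')$, this is Sali\'e's evaluation \cite[Lemma 12.4]{IK}. If $p\mid(D,D')$, both sides vanish. Multiplying over the primes $p\mid q$ gives the first assertion.

The bound for $|G_a|^2$ follows by expanding the square, since $u\mid2\ell t$ has $(2\ell,u)$ solutions $t\bmod u$. Finally, we have
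\begin{align*}
G_a(r+2\ell,r')&=e\big(-\bar qa(\ell+r)/u\big)\,G_a(r,r'),\\
G_a(r+u,r')&=e(\bar qr'/2\ell)\,G_a(r,r').
\end{align*}
The first identity follows from the substitution $t\mapsto t-1$, and the second is immediate. By the first, the summand of \eqref{eq:orth} has period $2\ell$ in $r$. By the second, shifting $r$ by $u$ multiplies it by $e(\bar q(r_1+r_2-r_3-r_4)/2\ell)$. This proves \eqref{eq:orth}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let
$$
\cM(m,X)=\sum_{\substack{[T]:\ X/2<D\leq X\\ R(T,m)>0}}|A(T)|^2 .
$$
In \eqref{eq:model} we have $R(T,m)\ll m^\ve$. The terms with $D>m^{1+\ve}$ are negligible, by \eqref{eq:mean}. Hence
\begin{equation}\label{eq:reduction}
\lambda(m)\ll1+m^{-1+\ve}\sup_{1\leq X\leq m^{1+\ve}}\cM(m,X).
\end{equation}
Discarding the condition $R(T,m)>0$ and using \eqref{eq:mean} gives $\lambda(m)\ll m^{1/2+\ve}$. This is already stronger than the bound $m^{5/9+\ve}$ of Lemma \ref{lem:kohnen}. We now make use of the discarded condition.

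\subsection{Estimate of coefficients on a sparse set}
To a finite set $\cS\subset\Xi_\ell$ we attach two numbers:
\begin{itemize}
\item $\nu(\cS)$ is the number of ordered pairs $(\xi,\xi')\in\cS^2$ with $r\equiv r'\bmod2\ell$;
\item $\kappa(\cS)$ is the largest number of elements of $\cS$ whose discriminants $D$ all have the same squarefree part.
\end{itemize}

\begin{proposition}\label{prop:sieve}
Let $\phi$ be a Jacobi cusp form of weight $k>2$ and index $\ell$, and let $X\geq\ell$. Let $\cS=-\cS\subset\Xi_\ell$ be a set on which $D\leq X$. Put $\nu=\nu(\cS)$ and $\kappa=\kappa(\cS)$. Then
$$
\sum_{\xi\in\cS}|A_\phi(\xi)|^2\ll_{k,\ve}
\lambda(\phi)\Big(\ell+X^{1/2+\ve}\nu^{1/4}(X\kappa+\ell\nu)^{1/4}\Big).
$$
\end{proposition}

When $X=\ell^2$, $\nu\asymp\ell$ and $\kappa\asymp1$, this saves a factor of about $\ell^{1/4}$ over both \eqref{eq:kohnen} and \eqref{eq:lower}.

Let $\Sigma$ denote the left hand side, which we may assume to be positive. Put
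$$
\beta_\xi=A_\phi(\xi)\Sigma^{-1/2},\qquad b_\xi=|\beta_\xi|\qquad(\xi\in\cS).
$$
Then $\sum b_\xi^2=1$ and $b_{-\xi}=b_\xi$.

For $r\in\ZZ/2\ell\ZZ$, let $\cS_r$ be the set of elements of $\cS$ with second coordinate $r$, and let $B(r)=\sum_{\xi\in\cS_r}b_\xi$. The inequalities of Cauchy--Schwarz and H\"older give
\begin{equation}\label{eq:43}
\sum_rB(r)^{4/3}\leq\sum_r|\cS_r|^{2/3}\Big(\sum_{\xi\in\cS_r}b_\xi^2\Big)^{2/3}\leq\nu^{1/3}.
\end{equation}

Next, let
$$
\cN(D_1,D_2,D_3,D_4)=\prod\big(\sqrt{D_1}\pm\sqrt{D_2}\pm\sqrt{D_3}\pm\sqrt{D_4}\big),
$$
where the product is over the eight choices of signs. It is even in each square root. Hence $\cN$ is a homogeneous polynomial of degree four in the $D_i$, with integer coefficients. For $q\geq1$, let
$$
E_q=\sum b_{\xi_1}b_{\xi_2}b_{\xi_3}b_{\xi_4},
$$
where the sum is over the quadruples in $\cS^4$ with
\begin{equation}\label{eq:quad}
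r_1+r_2\equiv r_3+r_4\bmod2\ell,\qquad q\mid\cN(D_1,D_2,D_3,D_4).
\end{equation}

\begin{lemma}\label{lem:energy}
For $Q\geq1$, we have $\sum_{q\leq Q}E_q\ll Q\kappa+X^\ve\nu$.
\end{lemma}

\begin{proof}
If $\cN\neq0$, then $\cN$ has $O(X^\ve)$ divisors. By Young's inequality on $\ZZ/2\ell\ZZ$ and \eqref{eq:43}, such quadruples contribute
$$
\ll X^\ve\|B*B\|_2^2\leq X^\ve\|B\|_{4/3}^4\leq X^\ve\nu .
$$

Suppose that $\cN=0$. Square roots of distinct squarefree integers are linearly independent over the rationals. So the four indices split into pairs $\{i,j\}$ and $\{i',j'\}$, such that within each pair the discriminants have the same squarefree part. Fix the splitting, and use
$$
2b_{\xi_1}b_{\xi_2}b_{\xi_3}b_{\xi_4}\leq b_{\xi_i}^2b_{\xi_{i'}}^2+b_{\xi_j}^2b_{\xi_{j'}}^2 .
$$
Given $\xi_i$ and $\xi_{i'}$, there are at most $\kappa$ choices for $\xi_j$. Then $r_{j'}$ is determined by \eqref{eq:quad}, and $\cN=0$ leaves at most four choices for $D_{j'}$. The second term is treated symmetrically. These quadruples therefore contribute $O(\kappa)$ to each $E_q$.
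\end{proof}

We use this to bound the bilinear forms
$$
W(c)=\sup\Big|\sum_{\xi,\xi'\in\cS}\alpha_\xi\,\alpha'_{\xi'}H_c(\xi,\xi')\Big|,
$$
where the supremum is over all complex coefficients with $|\alpha_\xi|,|\alpha'_\xi|\leq b_\xi$.

\begin{lemma}\label{lem:bilinear}
For $C\geq1$, we have
$$
\sum_{C\leq c<2C}W(c)\ll(XC)^\ve\,C^2\nu^{1/4}(\ell C\kappa+\ell\nu)^{1/4}.
$$
\end{lemma}

\begin{proof}
Write $c=uq$ as in Lemma \ref{lem:factor}, and put $h=(2\ell,u)$. We sum over $a$ and $\eta$ trivially, and absorb the factor $e(\bar q\bar an'/u)$ in $\alpha'_{\xi'}$. For some $a$, $\eta$ and $\alpha'$, this gives
\begin{equation}\label{eq:W}
W(c)\leq c\sum_{-\ell<r\leq\ell}\ \sum_{x\bmod q}\widetilde B(r,x)\,|\Phi(r,x)|,
\end{equation}
where
\begin{align*}
\widetilde B(r,x)&=\sum_{\xi\in\cS_r,\ D\equiv\eta x^2\bmod q}b_\xi,\\
\Phi(r,x)&=\sum_{\xi'\in\cS}\alpha'_{\xi'}G_a(r,r')
\sum_{\substack{x'\bmod q\\ \eta x'^2\equiv D'}}e\Big(\frac{w\eta xx'}q\Big).
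\end{align*}

Since $q$ is odd and squarefree, the congruence $\eta x^2\equiv D\bmod q$ has at most $d(q)$ solutions. Thus $\sum_x\widetilde B(r,x)\leq d(q)B(r)$, and \eqref{eq:43} gives
\begin{equation}\label{eq:first}
\Big(\sum_{r,x}\widetilde B(r,x)^{4/3}\Big)^{3/4}\leq d(q)\,\nu^{1/4}.
\end{equation}

Now expand $\sum_{r,x}|\Phi(r,x)|^4$ as a sum over four pairs $(\xi_i,x_i)$ with $\eta x_i^2\equiv D_i\bmod q$. By \eqref{eq:orth}, the sum over $r$ vanishes unless $r_1+r_2\equiv r_3+r_4\bmod2\ell$. It is always at most $2\ell(uh)^2$ in modulus. The sum over $x$ vanishes unless $x_1+x_2\equiv x_3+x_4\bmod q$, and in that case
$$
\cN(D_1,D_2,D_3,D_4)\equiv\eta^4\prod(x_1\pm x_2\pm x_3\pm x_4)\equiv0\bmod q .
$$
Hence
\begin{equation}\label{eq:second}
\sum_{r,x}|\Phi(r,x)|^4\leq2\ell q\,(uh)^2d(q)^4E_q .
\end{equation}
Applying H\"older's inequality to \eqref{eq:W}, and using \eqref{eq:first} and \eqref{eq:second}, we obtain
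$$
W(c)\ll c^{1+\ve}(uh)^{1/2}(\ell\nu)^{1/4}(qE_q)^{1/4}.
$$

For fixed $u<2C$, H\"older's inequality and Lemma \ref{lem:energy} give
$$
\sum_{q\leq2C/u}(qE_q)^{1/4}\ll X^\ve\,\frac Cu\,(C\kappa+\nu)^{1/4}.
$$
It remains to bound $\sum_u(h/u)^{1/2}$. Write $u=u_1u_2$, where every prime factor of $u_1$ divides $2\ell$, and $u_2$ is squarefull and coprime to $2\ell$. Then $h\leq u_1$. There are $O((\ell C)^\ve)$ possible values of $u_1\leq2C$, and $\sum_{u_2\leq2C}u_2^{-1/2}\ll\log2C$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
Let $P=\sum_{\xi\in\cS}\beta_\xi D^{k/2-3/4}P_\xi$. By \eqref{eq:pairing} we have $\langle\phi,P\rangle=\gamma_k\ell^{k-2}\Sigma^{1/2}$. We apply the Cauchy--Schwarz inequality, and evaluate $\|P\|^2$ by \eqref{eq:pairing} and \eqref{eq:petersson}. This gives
$$
\Sigma\ll\ell\,\lambda(\phi)\Big(1+\ell^{-1/2}\sum_\pm\sum_{c\geq1}c^{-3/2}|V_\pm(c)|\Big),
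$$
where
$$
V_\pm(c)=\sum_{\xi,\xi'\in\cS}\beta_\xi\overline{\beta_{\xi'}}\,H_c(\xi,\pm\xi')\,
J_{k-3/2}\Big(\frac{\pi\sqrt{DD'}}{\ell c}\Big).
$$

For $0<\sigma<k-3/2$ we have the absolutely convergent integral
$$
J_{k-3/2}(y)=\frac1{4\pi i}\int_{\operatorname{Re}s=\sigma}
\frac{\Gamma\big((k-3/2-s)/2\big)}{\Gamma\big((k+1/2+s)/2\big)}\Big(\frac y2\Big)^s\,ds .
$$
It separates $D$ from $D'$. Put $C_0=X/\ell$. Since $|(D/X)^{s/2}|\leq1$ and $b_{-\xi}=b_\xi$, we get
$$
V_\pm(c)\ll_\sigma(C_0/c)^\sigma W(c).
$$
Take $\sigma=\ve$ for $c\leq C_0$ and $\sigma=1$ for $c>C_0$. We apply Lemma \ref{lem:bilinear} in dyadic ranges. The ranges beyond $C_0$ form a convergent geometric series, and we obtain
$$
\sum_{c\geq1}c^{-3/2}|V_\pm(c)|\ll X^\ve C_0^{1/2}\nu^{1/4}(X\kappa+\ell\nu)^{1/4}.
$$
Since $\ell^{1/2}C_0^{1/2}=X^{1/2}$, this proves the proposition.
\end{proof}

\subsection{Estimate of $\kappa$ and $\nu$}
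Let $m\geq2$, $X\leq m^{3/2}$ and $\ell\leq X^{1/2}$. Let $\cS_{\ell}(m,X)$ be the set of $\xi\in\Xi_\ell$ such that $X/2<D\leq X$ and $R([\ell,r,n],m)>0$. This set is symmetric under $\xi\mapsto-\xi$.

\begin{lemma}\label{lem:sparse}
Let $g=(\ell,m)$. Then
$$
\kappa(\cS_\ell(m,X))\ll g\,m^\ve,\qquad
\nu(\cS_\ell(m,X))\ll m^\ve\,\frac{m+gX}{\ell}.
$$
\end{lemma}

\begin{proof}
For each $\xi$ in the set there are coprime integers $x,y$ with
\begin{equation}\label{eq:rep}
\ell x^2+rxy+ny^2=m .
\end{equation}
Since $\ell\neq m$, we have $y\neq0$, and we may assume that $y>0$. Putting $s=2\ell x+ry$, we get
\begin{equation}\label{eq:square}
s^2+Dy^2=4\ell m .
\end{equation}
In particular $y\leq Y:=(8\ell m/X)^{1/2}$. By \eqref{eq:rep}, the number $(\ell,y)$ divides $m$, and hence it divides $g$.

Suppose that $D=D_0f^2$ with $D_0$ fixed. Then \eqref{eq:square} leaves $O(m^\ve)$ possibilities for $(s,fy)$, and hence $O(m^\ve)$ possibilities for $(s,f,y)$. The congruence $ry\equiv s\bmod2\ell$ has at most $(2\ell,y)\leq2g$ solutions $r$. This proves the bound for $\kappa$.

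To bound $\nu$, fix $y$ and count the integers $x$ which occur for some $\xi$. By \eqref{eq:square},
$$
0<2\sqrt{\ell m}-|s|\leq\frac{Xy^2}{2\sqrt{\ell m}}\ll yX^{1/2}.
$$
Since $|r|\leq\ell\leq X^{1/2}$, the integer $x$ lies in one of two intervals of length $O(yX^{1/2}/\ell)$, which do not depend on $\xi$.

Moreover, $x$ is a unit modulo $y$ with $\ell x^2\equiv m\bmod y$. The quotient of two such units is a square root of $1$ modulo $y/(\ell,y)$. So $x$ lies in $O(m^\ve(g,y))$ classes modulo $y$. Altogether there are
$$
O\big(m^\ve(g,y)X^{1/2}/\ell\big)
$$
values of $x$ for each $y$.

Given $(x,y)$, equation \eqref{eq:rep} gives $rx\equiv(m-\ell x^2)/y\bmod y$, which determines $r$ modulo $y$. The triple $(x,y,r)$ then determines $n$. Two vectors $(x_1,y_1)$ and $(x_2,y_2)$ are therefore compatible with at most $1+2\ell(y_1,y_2)/y_1y_2$ common values of $r$. Thus
$$
\nu\ll m^\ve\frac X{\ell^2}\sum_{y_1,y_2\leq Y}(g,y_1)(g,y_2)\Big(1+\frac{\ell\,(y_1,y_2)}{y_1y_2}\Big).
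$$
The first term in the bracket contributes $O(m^\ve Y^2)$ to the double sum. In the second we use $(g,y_1)\leq g$, and sum over $y_1$ and then over $y_2$. It contributes $O(m^\ve g\ell)$. Since $XY^2=8\ell m$, the bound for $\nu$ follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $m\geq2$ and $X\leq m^{1+\ve}$. Represent each class counted in $\cM(m,X)$ by a form $[\ell,r,n]$ with $\ell=\min T\leq X^{1/2}$. Then
$$
\cM(m,X)\leq\sum_{\ell\leq X^{1/2}}\ \sum_{\xi\in\cS_\ell(m,X)}|A_{\phi_\ell}(\xi)|^2 .
$$
With $g=(\ell,m)$, Lemma \ref{lem:sparse} gives $\kappa\ll gm^\ve$ and $\nu\ll gm^{1+\ve}/\ell$. By Proposition \ref{prop:sieve}, the inner sum is
$$
\ll\lambda(\ell)\,m^{1/2+\ve}\Big(\frac{gm}\ell\Big)^{1/4}(gm)^{1/4}
=m^{1+\ve}\lambda(\ell)\,g^{1/2}\ell^{-1/4}.
$$
Lemma \ref{lem:multiples} and a dyadic decomposition now give
$$
\cM(m,X)\ll m^{1+\ve}\sum_{g\mid m}g^{1/2}\sum_{\ell\leq X^{1/2},\ g\mid\ell}\lambda(\ell)\,\ell^{-1/4}
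\ll m^{1+\ve}X^{3/8}.
$$
Inserting this in \eqref{eq:reduction}, we obtain $\lambda(m)\ll m^{3/8+\ve}$. Since $\|\phi_m\|^2=m^{k-1}\lambda(m)$, the theorem follows. \qed

\section{Proof of Theorems \ref{thm:two} and \ref{thm:three}}

\subsection{Proof of Theorem \ref{thm:two}}
We may assume that $T=[m,r,n]$ with $m=\min T\leq D^{1/2}$. Then $a(T)=c_{\phi_m}(n,r)$. By \eqref{eq:kohnen} and Theorem \ref{thm:main},
$$
a(T)\ll D^{(k-1)/2+\ve}\lambda(m)^{1/2}\ll m^{3/16}D^{(k-1)/2+\ve}.
$$
The second assertion follows, since $m^{3/16}\leq D^{3/32}$. \qed

\subsection{Proof of Theorem \ref{thm:three}}
Let $F\neq0$ be a cusp form of degree three, so that $k\geq12$. We may assume that $T$ is Minkowski reduced. Its upper left $2\times2$ block $K$ is then reduced. Writing $\Delta=\det K$, we have
$$
\Delta\ll(\det T)^{2/3},\qquad K_{11}\ll\Delta^{1/2}.
$$
Let $\phi_K$ be the Fourier--Jacobi coefficient of $F$ of index $K$. It is a Jacobi cusp form on $\HH\times\CC^2$. For $k>4$, the estimate of B\"ocherer and Kohnen \cite{BK} for the coefficients of such forms reads
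$$
a(T)\ll\Big(1+\frac{(\det T)^{1+\ve}}{\Delta^{3/2}}\Big)^{1/2}(\det T)^{k/2-1}\Delta^{5/4-k/2}\|\phi_K\|.
$$
In our range this becomes
\begin{equation}\label{eq:BK}
a(T)\ll(\det T)^{(k-1)/2+\ve}\Delta^{(1-k)/2}\|\phi_K\|.
\end{equation}

The theta decomposition for a matrix index \cite{Z} gives
$$
\|\phi_K\|^2\asymp\Delta^{-1/2}\int_{\SL_2(\ZZ)\backslash\HH}\ \sum_{\mu\in\ZZ^2/2K\ZZ^2}|h_\mu(\tau)|^2\,\tau_2^{k-3}\,d\tau_1\,d\tau_2 .
$$
Here $h_\mu(\tau)=\sum a(S)e(\tau\det S/\Delta)$, where $S$ runs over the positive definite half-integral matrices with upper left block $K$ and upper right block $\mu/2$. Arguing as for \eqref{eq:model}, we find that
\begin{equation}\label{eq:model3}
\|\phi_K\|^2\ll\Delta^{k-5/2}\sum_{S\ \mathrm{reduced}}R(S,K)\,|a(S)|^2(\det S)^{2-k}e^{-\det S/\Delta},
\end{equation}
where $R(S,K)$ is the number of pairs $(v_1,v_2)$ in $\ZZ^3$ with Gram matrix $K$ for the form $S$.

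We claim that
\begin{equation}\label{eq:R3}
R(S,K)\ll(\Delta\det S)^\ve\big(1+\Delta^{1/4}(\det S)^{-1/6}\big).
\end{equation}
An ellipse defined by an equation with integer coefficients of size at most $N$ contains $O(N^\ve)$ integer points. This follows by completing the square and using the divisor bound.

Since $S$ is reduced, we have $S_{33}\gg(\det S)^{1/3}$, and the third coordinate of $v_1$ takes $O(1+(K_{11}/S_{33})^{1/2})$ values. For each of them, $v_1$ lies on an ellipse. Given $v_1$, the value of $K_{12}$ confines $v_2$ to a coset of a lattice of rank two, and the value of $K_{22}$ confines it to an ellipse in that coset. In both cases the coefficients can be taken polynomially bounded in $\Delta\det S$. This proves \eqref{eq:R3}.

Next, the boundedness of $(\det\operatorname{Im}Z)^{k/2}F(Z)$ and Parseval's identity show that
$$
\sum_{S:\ S_{ii}\leq t_i}|a(S)|^2\ll(t_1t_2t_3)^k
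$$
for all $t_1,t_2,t_3\geq1$. The reduced matrices with $\det S\leq X$ are covered by $O(\log^3(2+X))$ such boxes with $t_1t_2t_3\ll X$. Their total contribution is therefore $O(X^{k+\ve})$. Inserting this and \eqref{eq:R3} in \eqref{eq:model3}, we obtain
$$
\|\phi_K\|^2\ll\Delta^{k-5/2+\ve}\big(\Delta^2+\Delta^{1/4}\Delta^{11/6}\big)\ll\Delta^{k-5/12+\ve}.
$$
Finally, \eqref{eq:BK} gives
$$
a(T)\ll(\det T)^{(k-1)/2+\ve}\Delta^{7/24}\ll(\det T)^{k/2-11/36+\ve}.\qquad\qed
$$

\end{document}
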